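\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dr}{\mathscr{D}}
\newcommand{\Sr}{\mathscr{S}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vi}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assum}[thm]{Assumption}

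\title{\sc Finite time extinction of the $L^2$-solutions of a damped nonlinear Schr\"odinger equation in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Schr\"odinger equation in $\R^N$ with a damping term of order $m\in[0,1)$. Finite time extinction was known for $N\le3$ and regular initial data. We prove it for every $u_0\in L^2(\R^N)$. Without a source, the extinction time is at most $C\|u_0\|_{L^2}^\gamma$, where $\gamma=\frac{4(1-m)}{4+N(1-m)}$, and this exponent is optimal. We also find the optimal power at which a source has to vanish for the extinction to occur at a prescribed time. If $N(1-m)<8(1+m)$, in particular if $N\le8$ and $0<m<1$, the main tool is the decoupling theorem of Bourgain and Demeter. For the remaining values of $N$ and $m$ we also use the Kakeya maximal estimate, which follows from the local smoothing theorem in a recent preprint of OpenAI.
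\end{abstract}

\tableofcontents

\section{Introduction and explanation of the method}
\label{intro}

This paper deals with the Cauchy problem
\begin{equation}
\label{nls}
\vi u_t+\Delta u+a|u|^{m-1}u=f(t,x)\ \text{ in }(0,\infty)\times\R^N,\qquad u(0)=u_0,
\end{equation}
where $0\le m<1$ and $\Im(a)>0$. When $f=0$, the mass formally obeys
\begin{equation}
\label{mass}
\frac12\frac{\d}{\d t}\|u(t)\|_{L^2}^2+\Im(a)\|u(t)\|_{L^{m+1}}^{m+1}=0.
\end{equation}
Since $m+1<2$, one may hope that $u$ is identically zero after a finite time.

Carles and Gallo~\cite{CG} discovered this phenomenon on compact manifolds of dimension at most three. Carles and Ozawa~\cite{CO} treated $\R^N$ with $N\le2$ and a harmonic confinement, and B\'egout and D\'iaz~\cite{BD20} treated bounded domains. Our starting point is the work of B\'egout~\cite{B} on \eqref{nls}. For $0<m<1$, he proved extinction in finite time when $N=1$ and $u_0\in H^1(\R)$, and when $N\le3$ and $u_0\in H^2(\R^N)\cap L^{2m}(\R^N)$. For $H^2$ data he obtained exponential decay if $N=4$ and algebraic decay if $N\ge5$. For $L^2$ data he obtained convergence to zero, without a rate. B\'egout and D\'iaz later added potentials and general domains~\cite{BD22}, the critical values of $a$~\cite{BD23}, and the case $m=0$ in unbounded domains~\cite{BD24}. As far as we know, extinction has not been proved for $N\ge4$, nor for general $L^2$ data in any dimension.

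These papers combine \eqref{mass} with a bound in $H^\ell$ and a Gagliardo--Nirenberg inequality. This gives extinction when $\ell>\frac N2$, and the low regularity of the nonlinearity limits the available bounds to $\ell\le2$. The dispersion of the equation plays no part in that argument.

We use dispersion in place of regularity. The equation is invariant under
\begin{equation}
\label{scaling}
u_\lambda(t,x)=\lambda^{-\frac1{1-m}}u(\lambda t,\sqrt\lambda\,x),\qquad
f_\lambda(t,x)=\lambda^{-\frac m{1-m}}f(\lambda t,\sqrt\lambda\,x),\qquad\lambda>0,
\end{equation}
and $\|u_\lambda(0)\|_{L^2}=\lambda^{-1/\gamma}\|u_0\|_{L^2}$, where
\begin{equation}
\label{gamma}
\gamma=\frac{4(1-m)}{4+N(1-m)},\qquad\text{that is,}\qquad\frac1\gamma=\frac1{1-m}+\frac N4.
\end{equation}
So, for $f=0$, the best possible statement is that every $L^2$-solution vanishes by the time $C\|u_0\|_{L^2}^\gamma$. This is what we prove (Theorem~\ref{thmext} and Corollary~\ref{corall}). The same exponent appears in~\cite{BD26} for the complex Ginzburg--Landau equation, where the diffusion supplies a gradient term which is absent from \eqref{mass}.

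\medskip
Let us explain the method, with $f=0$. By scaling, it suffices to show that a solution of unit mass loses a fixed fraction of it during the time interval $(0,1)$. By \eqref{mass}, this can fail only if $u$ concentrates on a set $E$ of small measure. Set $p=m+1$ and $F=\vi u_t+\Delta u$. Identity \eqref{mass} bounds $u$ in $L^p_{t,x}$, and hence $F$ in $L^{p'}_{t,x}$. We exclude concentration by a linear estimate on $(0,1)\times\R^N$: for some $q>2$,
\begin{equation}
\label{introgain}
\|u\|_{L^q_{t,x}}\le C\Big(\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^p_{t,x}}+\|F\|_{L^{p'}_{t,x}}\Big).
\end{equation}
The Strichartz estimates do not give \eqref{introgain}, because they require a source whose space exponent is at most $2$, whereas $p'>2$.

To prove \eqref{introgain}, we expand $e^{-\vi t\Delta}u(t)$ in the Haar basis in time. Each term gives a free solution on a dyadic interval of length $\tau$. After rescaling, this interval is $(0,1)$ and the measure of $E$ is at most $n=\tau^{-N/2}$. We split the free solution into wave packets, each of which lives on a tube.
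\begin{itemize}
\item The \emph{light} packets are those whose tube meets $E$ in a small set. They contribute little on $E$, by the refined decoupling inequality of Guth, Iosevich, Ou and Wang~\cite{GIOW}, also found by Du and Zhang, in the weighted form introduced by Carbery, Iliopoulou and Wang~\cite{CIW} (see also~\cite{CLPY}). That inequality loses a small power of the frequency, which is unbounded for $L^2$ data. We replace this loss by a small power of $n$, using the fact that packets with very different velocities hardly meet.
\item For the \emph{heavy} packets we use the equation. If $b(t)$ is the amplitude of $u$ on one packet, the square of its oscillation is bounded by $4\int|b||b'|\,\d t$. Summing over the packets, we obtain essentially $\|u\|_{L^p}\|F\|_{L^{p'}}$, with a loss which depends on how the heavy tubes overlap.
\item An elementary count of the heavy tubes makes this loss acceptable if $N(1-m)<8(1+m)$. The Kakeya maximal estimate makes it acceptable for all $N$ and $m$.
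\end{itemize}

Our notation is as follows. Functions are complex-valued, $p'$ is the conjugate exponent of $p$, and $\|\cdot\|_r$ is the norm of $L^r(\R^N)$. We write $\langle\vphi,\psi\rangle=\int_{\R^N}\vphi\overline\psi\,\d x$, $\widehat\vphi(\xi)=\int e^{-\vi x\cdot\xi}\vphi(x)\,\d x$, $U(t)=e^{\vi t\Delta}$ and $S=(0,1)\times\R^N$. The measure of a set $E$ is $|E|$, its section at time $t$ is $E_t$, and the cardinality of a set $Z$ is $\#Z$. The letters $C$ and $c$ denote positive constants which depend only on $N$ and on the fixed exponents. Any further dependence is indicated.

Section~\ref{exiuni} recalls the facts we need about weak solutions, and Section~\ref{finite} contains our results. Estimate \eqref{introgain} is proved in Section~\ref{proofgain}, and the extinction theorems in Section~\ref{proofext}.

\section{Existence and uniqueness of the solutions}
\label{exiuni}

\begin{assum}
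\label{ass}
We have $0\le m<1$, $\Im(a)>0$ and $2\sqrt m\,\Im(a)\ge(1-m)|\Re(a)|$.
\end{assum}

A \emph{weak solution}, or $L^2$-solution, of \eqref{nls} is a limit in $C([0,T];L^2(\R^N))$, for every $T>0$, of strong solutions whose sources converge to $f$ in $L^1((0,T);L^2(\R^N))$. This class is invariant under \eqref{scaling} and under forward translations in time. The next theorem is proved in~\cite{B} when $m>0$ and $2\sqrt m\,\Im(a)\neq(1-m)\Re(a)$, in~\cite{BD23} when $m>0$ and equality holds, and in~\cite{BD24} when $m=0$. We refer to these papers for the notion of strong solution, which we shall not use.

\begin{thm}[\cite{B,BD23,BD24}]
\label{thmweak}
Suppose that Assumption~$\ref{ass}$ holds. For any $u_0\in L^2(\R^N)$ and $f\in L^1_\loc([0,\infty);L^2(\R^N))$, problem \eqref{nls} has a unique weak solution $u\in C([0,\infty);L^2(\R^N))$. It has the following properties.
\begin{enumerate}[$1)$]
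\item We have $\vi u_t+\Delta u+aG=f$ in $\Dr'((0,\infty)\times\R^N)$, where $G=|u|^{m-1}u$ if $m>0$, and $\|G\|_{L^\infty}\le1$ if $m=0$.
\item For $t\ge t_0\ge0$,
\begin{equation}
\label{L2}
\frac12\|u(t)\|_2^2+\Im(a)\int_{t_0}^t\|u(t')\|_{m+1}^{m+1}\,\d t'\le\frac12\|u(t_0)\|_2^2+\Im\int_{t_0}^t\langle f(t'),u(t')\rangle\,\d t'.
\end{equation}
\item If $\tilde u$ is a weak solution with source $\tilde f$ then, for $t\ge t_0\ge0$,
\begin{equation}
\label{contr}
\|u(t)-\tilde u(t)\|_2\le\|u(t_0)-\tilde u(t_0)\|_2+\int_{t_0}^t\|f(t')-\tilde f(t')\|_2\,\d t'.
\end{equation}
\end{enumerate}
\end{thm}

\section{Finite time extinction}
\label{finite}

A \emph{$\rho$-tube} is the $\rho$-neighborhood of a unit segment. The \emph{Kakeya maximal estimate in $\R^d$} is the following statement: for any $\eps>0$, any $0<\rho<1$ and any family of $\rho$-tubes $T$ with $\rho$-separated directions,
\begin{equation}
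\label{kakeya}
\Big\|\sum_T\one_T\Big\|_{L^{\frac d{d-1}}(\R^d)}\le C_\eps\rho^{-\eps}\Big(\sum_T|T|\Big)^{\frac{d-1}d}.
\end{equation}
We state our theorems so as to show exactly where it is needed.

\begin{assum}
\label{assN}
We have $N\ge1$, $0\le m<1$, and at least one of the following holds.
\begin{enumerate}[$1)$]
\item $N(1-m)<8(1+m)$.
\item The Kakeya maximal estimate is true in $\R^{N+1}$.
\end{enumerate}
\end{assum}

\begin{thm}[\textbf{Finite time extinction of the $L^2$-solutions}]
\label{thmext}
Suppose that Assumptions~$\ref{ass}$ and~$\ref{assN}$ hold, and let $\gamma$ be given by \eqref{gamma}. There exist $C_\star>0$ and $\eps_\star>0$, depending only on $a$, $N$ and $m$, with the following properties. Let $u_0\in L^2(\R^N)$ and $T_0\ge0$, let $f\in L^1((0,\infty);L^2(\R^N))$ vanish for almost every $t>T_0$, and let $u$ be the weak solution of \eqref{nls}.
\begin{enumerate}[$a)$]
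\item We have $u(t)=0$ for every $t\ge T_\star$, where
\begin{equation}
\label{T*}
T_\star=T_0+C_\star\|u(T_0)\|_2^\gamma.
\end{equation}
\item If, in addition,
\begin{equation}
\label{small}
\|u_0\|_2\le\eps_\star T_0^{\frac1\gamma}\quad\text{and}\quad\int_t^{T_0}\|f(t')\|_2\,\d t'\le\eps_\star(T_0-t)^{\frac1\gamma}\ \text{ for all }t\in[0,T_0],
\end{equation}
then $u(t)=0$ for every $t\ge T_0$.
\end{enumerate}
\end{thm}

Condition 2) of Assumption~\ref{assN} is now available in every dimension. Indeed, Sogge's local smoothing conjecture is proved in the preprint~\cite[Theorem~1.1]{OAI}; see~\cite{W} for an exposition. The statement is that, for all $d\ge2$ and $\eps>0$,
\begin{equation}
\label{LS}
\big\|e^{\vi t\sqrt{-\Delta}}\vphi\big\|_{L^{\frac{2d}{d-1}}((1,2)\times\R^d)}\le C_{d,\eps}\|\vphi\|_{W^{\eps,\frac{2d}{d-1}}(\R^d)},\qquad\vphi\in\Sr(\R^d).
\end{equation}
It is classical that \eqref{LS} implies the Bochner--Riesz conjecture in $\R^d$ (\cite{So,BHS}), that the latter implies the restriction conjecture for the sphere (\cite{T}), and that the restriction conjecture implies \eqref{kakeya} (\cite{Bo}, \cite[Chapter~10]{Wo}). This gives the following.

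\begin{cor}[\textbf{All dimensions}]
\label{corall}
By \eqref{LS} with $d=N+1$, the conclusions of Theorem~$\ref{thmext}$ hold for every $N\ge1$ and all $m$ and $a$ satisfying Assumption~$\ref{ass}$.
\end{cor}

\begin{rmk}
\label{rmkdep}
We quote \eqref{LS} from a recent preprint, and we do not reprove it. It is needed only when $m\le\frac{N-8}{N+8}$. In all other cases Theorem~\ref{thmext} rests on refereed results alone. These cases include every $m\in(0,1)$ if $N\le8$, and $m=0$ if $N\le7$.
\end{rmk}

Neither exponent in Theorem~\ref{thmext} can be improved.

\begin{thm}[\textbf{Optimality}]
\label{thmopt}
Suppose that Assumptions~$\ref{ass}$ and~$\ref{assN}$ hold.
\begin{enumerate}[$1)$]
\item Let $T(u_0)$ be the first time at which the weak solution with $f=0$ vanishes. There is $K\in(0,\infty)$ such that $\sup\{T(u_0);\ \|u_0\|_2=R\}=KR^\gamma$ for every $R>0$.
\item Let $0<\alpha<\frac1\gamma$, $\eps>0$ and $T_0>0$. There is $f\in L^1((0,\infty);L^2(\R^N))$ such that $\int_t^\infty\|f(t')\|_2\,\d t'\le\eps(T_0-t)_+^\alpha$ for all $t\ge0$, and such that the weak solution with $u_0=0$ satisfies $u(T_0)\ne0$.
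\end{enumerate}
\end{thm}

\begin{rmk}
\label{rmkcomp}
In~\cite[Theorem~3.1]{B}, one has $u_0\in H^\ell(\R^N)$ with $\ell\in\{1,2\}$ and $N<2\ell$, the source is $W^{1,1}$ in time, and the bound on $T_\star$ involves $\sup_t\|u(t)\|_{H^\ell}$. Extinction at time $T_0$ is obtained there when $\|f(t)\|_2\le\eps(T_0-t)^{\alpha-1}$ with $\alpha=\frac{2\ell}{(1-m)(2\ell-N)}$, under a smallness condition in Sobolev norms. This value of $\alpha$ is always larger than $\frac1\gamma$.
\end{rmk}

\begin{rmk}
\label{rmkgen}
The proof of $a)$ uses only a bound on $|\vi u_t+\Delta u|$ and the mass inequality (Lemma~\ref{lemabs}). It therefore applies for any $a$ with $\Im(a)>0$, to any distributional solution in $C([0,\infty);L^2(\R^N))$ which satisfies \eqref{L2}. When $m=0$, the condition that $f$ vanish after $T_0$ may be weakened to $\|f\|_{L^\infty((T_0,\infty)\times\R^N)}<\Im(a)$, and $C_\star$ then depends on this norm too. For strong solutions and $N=1$, this last case is in~\cite{BD24}.
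\end{rmk}

Theorem~\ref{thmext} comes from the following linear result.

\begin{thm}[\textbf{Gain of integrability}]
\label{thmgain}
Suppose that Assumption~$\ref{assN}$ holds and let $p=m+1$. There exist $q>2$ and $C>0$, depending only on $N$ and $m$, such that
\begin{equation}
\label{gain}
\|u\|_{L^q(S)}\le C\Big(\sup_{0\le t\le1}\|u(t)\|_2+\|u\|_{L^p(S)}+\|\vi u_t+\Delta u\|_{L^{p'}(S)}\Big),
\end{equation}
for any $u\in C([0,1];L^2(\R^N))\cap L^p(S)$ with $\vi u_t+\Delta u\in L^{p'}(S)$.
\end{thm}

\section{Proof of the gain of integrability}
\label{proofgain}

In this section,
\begin{equation*}
\sigma=\frac1p-\frac12=\frac12-\frac1{p'}\in\Big(0,\frac12\Big],\qquad q_0=\frac{2(N+2)}N,\qquad s=\frac{N+2}2,
\end{equation*}
so that $\frac1s+\frac2{q_0}=1$. Condition 1) of Assumption~\ref{assN} reads $N\sigma<4$. If it holds, we set $\beta=\frac12$. Otherwise condition 2) holds, and we set $\beta=\frac1{N\sigma}$. In both cases,
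\begin{equation}
\label{beta}
\beta>0\quad\text{and}\quad N\sigma\beta<2.
\end{equation}

For an integer $\lambda\ge1$, a \emph{$\lambda$-cube} of $\Z^d$ is a translate of $\{0,\dots,\lambda-1\}^d$. We tile $\Z^d$ by the cubes $\lambda j+\{0,\dots,\lambda-1\}^d$, $j\in\Z^d$, and we call the class of $j$ in $(\Z/2\Z)^d$ the \emph{parity} of the cube. Two distinct cubes of the same parity are at distance at least $\lambda$.

We shall use the Strichartz estimate $\|U(\cdot)\vphi\|_{L^{q_0}(\R^{1+N})}\le C\|\vphi\|_2$ of~\cite{St}, and the decoupling theorem. The form below follows from \cite[Theorem~1.1]{BoD} by a parabolic dilation, after splitting the indices into boundedly many separated families.

\begin{thm}[Bourgain and Demeter~\cite{BoD}]
\label{thmBD}
Let $L\ge1$, $\eps>0$, and let $\lambda\ge1$ be an integer. For $j\in\{0,\dots,\lambda-1\}^N$, let $G_j\in\Sr(\R^{1+N})$ have its space-time Fourier transform supported in $\{(\xi_0,\xi);\ |\xi-j|\le L,\ |\xi_0+|\xi|^2|\le L\}$. Then
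\begin{equation*}
\Big\|\sum_jG_j\Big\|_{L^{q_0}(\R^{1+N})}^2\le C_{L,\eps}\lambda^\eps\sum_j\|G_j\|_{L^{q_0}(\R^{1+N})}^2.
\end{equation*}
\end{thm}

We now define the wave packets. Fix $g\in\Sr(\R^N)$ such that $\widehat g$ is real, supported in $[-1,1]^N$, and satisfies $\sum_{k\in\Z^N}\widehat g(\xi-k)^2=1$. For $z=(y,k)\in\Z^N\times\Z^N$, let $g_z(x)=e^{\vi k\cdot(x-y)}g(x-y)$. Parseval's identity on the cubes $k+[-\pi,\pi]^N$ gives $\sum_z|\langle\vphi,g_z\rangle|^2=\|\vphi\|_2^2$. Hence
\begin{equation}
\label{frame}
\vphi=\sum_z\langle\vphi,g_z\rangle g_z\qquad\text{and}\qquad\Big\|\sum_zc_zg_z\Big\|_2^2\le\sum_z|c_z|^2,
\end{equation}
for $\vphi\in L^2(\R^N)$ and $(c_z)\in\ell^2$. Set
\begin{gather*}
\psi_z(t,x)=(U(t)g_z)(x)=e^{\vi(k\cdot(x-y)-t|k|^2)}(U(t)g)(x-y-2tk),\\
w_z(t,x)=(1+|t|+|x-y-2tk|)^{-N-1}.
\end{gather*}
Then $|\psi_z|\le Cw_z$ on $S$. Finally, fix $\zeta\in\Sr(\R)$ with $|\zeta|\ge1$ on $[0,1]$ and $\widehat\zeta$ supported in $[-1,1]$, and let $\Psi_z(t,x)=\zeta(t)\psi_z(t,x)$. We have $\Psi_z\in\Sr(\R^{1+N})$ and $|\Psi_z(t,x)|=|\Psi_0(t,x-y-2tk)|$. The Fourier transform of $\Psi_z$ is supported in $\{\xi\in k+[-1,1]^N,\ |\xi_0+|\xi|^2|\le1\}$.

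The first lemma is the weighted refined decoupling inequality of~\cite{GIOW,CIW}, written for these packets. We include a proof, which follows the induction of~\cite{GIOW}.

\begin{lem}
\label{lemdec}
Let $\eps>0$, let $Q_0$ be a $\lambda$-cube of $\Z^N$ and let $Z\subset\Z^N\times Q_0$ be finite. For any coefficients $c_z$ and any nonnegative $\omega\in L^s(\R^{1+N})$,
\begin{equation}
\label{dec}
\int_{\R^{1+N}}\Big|\sum_{z\in Z}c_z\Psi_z\Big|^2\omega\le C_\eps\lambda^\eps\max_{z\in Z}\Big(\int_{\R^{1+N}}\omega^sw_z\Big)^{\frac1s}\sum_{z\in Z}|c_z|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $D(\lambda)$ be the least constant which can replace $C_\eps\lambda^\eps$ in \eqref{dec}. It is nondecreasing in $\lambda$. It is finite, because $\sum_{z\in Z}|\Psi_z|\le C\lambda^N$ gives $|\sum c_z\Psi_z|^2\le C\lambda^N\sum|c_z|^2|\Psi_z|$, while $\int|\Psi_z|\omega\le C(\int\omega^sw_z)^{1/s}$ by H\"older's inequality. We claim that
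\begin{equation}
\label{ind}
D(\lambda^2)\le C_\eps\lambda^\eps D(\lambda).
\end{equation}
Iterating \eqref{ind} gives $D(2^{2^l})\le C_\eps^l2^{\eps2^l}D(2)$, which proves the lemma since $\eps$ is arbitrary.

Let $Q_0$ be a $\lambda^2$-cube. By a Galilean change of variables we may take $Q_0=\{0,\dots,\lambda^2-1\}^N$. Split it into $\lambda^N$ cubes $Q$ of side $\lambda$, and write accordingly $v=\sum c_z\Psi_z=\sum_Qv_Q$. Tile $\R^{1+N}$ by boxes $B=(t_B,x_B)+[0,\lambda^{-2})\times[0,1)^N$. Fix $\eta\in\Sr(\R^{1+N})$ with $|\eta|\ge1$ on $[0,1]^{1+N}$ and with Fourier support in the unit ball. Let $\eta_B(t,x)=\eta(\lambda^2(t-t_B),x-x_B)$.

On the Fourier support of $\eta_Bv_Q$, the point $\xi$ lies within $C\lambda$ of the corner of $Q$, and $|\xi_0+|\xi|^2|\le C\lambda^2$. After dividing $\xi$ by $\lambda$ and $\xi_0$ by $\lambda^2$, we may apply Theorem~\ref{thmBD}. With $\omega_B=\|\omega\|_{L^s(B)}$, we get
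\begin{equation*}
\int|v|^2\omega\le\sum_B\omega_B\|\eta_Bv\|_{L^{q_0}}^2\le C_\eps\lambda^\eps\sum_Q\sum_B\omega_B\|\eta_Bv_Q\|_{L^{q_0}}^2.
\end{equation*}
Choose $h_{Q,B}\ge0$ with $\|h_{Q,B}\|_{L^s}=1$ and $\|\eta_Bv_Q\|_{L^{q_0}}^2=\int|\eta_Bv_Q|^2h_{Q,B}$. Then
\begin{equation}
\label{dec1}
\int|v|^2\omega\le C_\eps\lambda^\eps\sum_Q\int|v_Q|^2\omega_Q,\qquad\text{where }\omega_Q=\sum_B\omega_B|\eta_B|^2h_{Q,B}.
\end{equation}
Since $\sum_B|\eta_B|^2\le C$, H\"older's inequality gives $\omega_Q^s\le C\sum_B\omega_B^s|\eta_B|^2h_{Q,B}^s$. In particular, $\omega_Q\in L^s$. For $z\in Z$ we have $|k|\le C\lambda^2$, and therefore
\begin{equation*}
w_z(t,x)\le Cw_z(t',x')\big(1+\lambda^2|t-t'|+|x-x'|\big)^{N+1}.
\end{equation*}
It follows that $\sup_{\R^{1+N}}|\eta_B|^2w_z\le C\inf_Bw_z$, and so
\begin{equation*}
\int\omega_Q^sw_z\le C\sum_B\omega_B^s\inf_Bw_z\le C\int\omega^sw_z.
\end{equation*}
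Applying the definition of $D(\lambda)$ to each term of \eqref{dec1}, we obtain \eqref{ind}.
\end{proof}

In the next four lemmas, $n\ge1$, $0<\delta\le1$, and $E\subset S$ is a measurable set with $|E|\le n$. We put
\begin{equation*}
e(z)=\int_Ew_z\qquad\text{and}\qquad Z_\delta=\{z\in\Z^{2N};\ e(z)>\delta\}.
\end{equation*}
The packets indexed by $Z_\delta$ are the heavy ones. We count them by the familiar observation that two points determine a line, as in~\cite{Dr}.

\begin{lem}
\label{lemcount}
We have $\#Z_\delta\le C\delta^{-N-2}n^2$.
\end{lem}

\begin{proof}
Let $e(z,t)=\int_{E_t}w_z(t,x)\,\d x$, which is bounded by a constant $C_0$. For $z\in Z_\delta$,
\begin{equation}
\label{count1}
\iint_{|t-t'|\ge\frac\delta{4C_0}}e(z,t)e(z,t')\,\d t\,\d t'\ge e(z)\Big(e(z)-\frac\delta2\Big)\ge\frac{\delta^2}2.
\end{equation}
For distinct $t,t'\in(0,1)$, we may compare the sum over $z$ with an integral:
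\begin{equation*}
\sum_zw_z(t,x)w_z(t',x')\le C\iint_{\R^{2N}}\frac{\d y\,\d k}{(1+|x-y-2tk|)^{N+1}(1+|x'-y-2t'k|)^{N+1}}=\frac C{|t-t'|^N}.
\end{equation*}
Hence the sum over $z$ of the left-hand side of \eqref{count1} is at most $C\delta^{-N}|E|^2$.
\end{proof}

The point of the next estimate is that it involves no bound on the frequencies.

\begin{lem}[\textbf{Light packets}]
\label{lemlight}
For any $\eps>0$ and $(c_z)\in\ell^2$,
\begin{equation}
\label{light}
\Big\|\sum_{z\notin Z_\delta}c_z\psi_z\Big\|_{L^2(E)}^2\le C_\eps n^\eps\delta^{\frac1{N+2}}\sum_z|c_z|^2.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $|E|>0$, so that $e(z)>0$ for all $z$. The series converges in $L^2(S)$ by \eqref{frame}. It is enough to prove \eqref{light} for the sum over $Z=\{z;\ \frac\delta2<e(z)\le\delta\}$. Indeed, we may then apply this case with $2^{-l}\delta$ in place of $\delta$, and sum the square roots over $l\ge0$.

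By Lemma~\ref{lemcount}, $\#Z\le M$, where $M=C\delta^{-N-2}n^2\ge1$. Let $\lambda=\lceil M/\delta\rceil$ and tile $\Z^N$ by $\lambda$-cubes $Q$. At the cost of a constant factor, we may keep only those $z=(y,k)$ for which $k$ lies in a cube of a given parity. Let $v_Q$ be the sum of the terms $c_z\psi_z$ with $k\in Q$. Lemma~\ref{lemdec} with $\omega=\one_E$ gives
\begin{equation*}
\sum_Q\int_E|v_Q|^2\le C_\eps\lambda^\eps\delta^{\frac2{N+2}}\sum_z|c_z|^2.
\end{equation*}
If $k$ and $k'$ lie in different cubes, then $|k-k'|\ge\lambda$ and
\begin{equation*}
\int_S|\psi_z\psi_{z'}|\le C\int_0^1\frac{\d t}{(1+|y-y'+2t(k-k')|)^{N+1}}\le\frac C\lambda.
\end{equation*}
Thus $\sum_{Q\ne Q'}\int_E|v_Qv_{Q'}|\le C\lambda^{-1}M\sum|c_z|^2\le C\delta\sum|c_z|^2$. Since $\lambda\le Cn^2\delta^{-N-3}$ and $\eps$ may be taken as small as we wish, \eqref{light} follows.
\end{proof}

For $t\in[0,1]$ and $j\in\Z^N$, let
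\begin{equation*}
Z(t,j)=\big\{(y,k)\in Z_\delta;\ y+2tk\in j+[0,1)^N\big\}.
\end{equation*}
These are the heavy packets located in the cell $j$ at time $t$. The next lemma is the only place where Assumption~\ref{assN} is used to obtain geometric information. Set $A=2(N+1)^2+2$.

\begin{lem}
\label{lemcells}
For every $t_0\in[0,1]$, the number of $j\in\Z^N$ such that $\#Z(t_0,j)>n^\beta$ is at most $C\delta^{-A}n^{1+\beta}$.
\end{lem}

\begin{proof}
If condition 1) of Assumption~\ref{assN} holds, then $\beta=\frac12$ and the result follows at once from Lemma~\ref{lemcount}. So assume condition 2). We shall bound the number of all $j$ for which $Z(t_0,j)$ is nonempty. Choose one element in each such set, and write $x_z=y+2t_0k$. We proceed in two steps.

\textbf{Step 1: Reduction to a bounded range of $z$.}
Let $r=C_1/\delta$ and
\begin{equation*}
T_z=\big\{(t,x)\in S;\ |t-t_0|\ge r^{-1},\ |x-y-2tk|\le r\big\}.
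\end{equation*}
We have $\int_{S\setminus T_z}w_z\le C/r$ and $w_z\le1$. So, for $C_1\ge1$ large enough, $|E\cap T_z|\ge\frac\delta2$ for every $z\in Z_\delta$.

Let $M=C\delta^{-N-2}n^2\ge1$ be the bound in Lemma~\ref{lemcount}, and let $\lambda=\lceil C_2r^{N+1}M/\delta\rceil$ with $C_2\ge4$. Thus $4r\le\lambda\le Cn^2\delta^{-2N-4}$. Tile $\Z^{2N}$ by $\lambda$-cubes $Q$. Sort the chosen elements into $8^N$ classes, according to $j$ modulo $2$ and to the parity of the cube containing $z$. It suffices to bound the cardinality of one class $Z'$. The points $x_z$, $z\in Z'$, are $1$-separated.

Suppose that $z,z'\in Z'$ lie in different cubes and that $T_z$ meets $T_{z'}$. Then $|y-y'|\le2r+2|k-k'|$, so $\lambda\le|z-z'|\le2r+3|k-k'|$ and $|k-k'|\ge\frac\lambda6$. Consequently, for $C_2$ large enough,
\begin{equation*}
|T_z\cap T_{z'}|\le\frac{Cr^{N+1}}{|k-k'|}\le\frac\delta{4M}.
\end{equation*}
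The sets
\begin{equation*}
E_Q=\Big(E\cap\bigcup_{z\in Z'\cap Q}T_z\Big)\setminus\bigcup_{z\in Z'\setminus Q}T_z
\end{equation*}
are pairwise disjoint, and $|E_Q\cap T_z|\ge\frac\delta4$ for $z\in Z'\cap Q$. It is now enough to prove that
\begin{equation}
\label{cells1}
\#(Z'\cap Q)\le C_\eps\lambda^\eps\delta^{1-A}|E_Q|,\qquad\text{for any }\eps>0.
\end{equation}
Indeed, we then sum over $Q$ and take $\eps$ so small that $\lambda^\eps\le Cn^\beta\delta^{-1}$.

\textbf{Step 2: Proof of \eqref{cells1}.}
We use a projective map which turns positions at time $t_0$ into directions, as in~\cite{T}. After a shear $(t,x)\mapsto(t,x-y_0-2tk_0)$ with $(y_0,k_0)\in Q$, we may assume that $|x_z|\le3\sqrt N\lambda$ on $Q$. Let $\rho=(3\sqrt N\lambda)^{-1}$ and
\begin{equation*}
\Phi(t,x)=(\theta,X)=\frac1{r(t-t_0)}(1,\rho x),\qquad r^{-1}\le|t-t_0|\le1.
\end{equation*}
This map is injective and $r^{-1}\le|\theta|\le1$. Its Jacobian has absolute value $r\rho^N|\theta|^{N+2}$, which lies between $r^{-N-1}\rho^N$ and $r\rho^N$. Moreover,
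\begin{equation*}
\Phi(T_z)\subset\Big\{(\theta,X);\ |\theta|\le1,\ \Big|X-\theta\rho x_z-\frac{2\rho k}r\Big|\le\rho r\Big\}.
\end{equation*}
This set is covered by $Cr^N$ $\rho$-tubes parallel to $(1,\rho x_z)$. For one of them, say $\widetilde T_z$, we have
\begin{equation*}
|\Phi(E_Q)\cap\widetilde T_z|\ge c\,r^{-2N-1}\rho^N\delta\ge c\,\delta^{2N+2}|\widetilde T_z|.
\end{equation*}
The directions of the tubes $\widetilde T_z$, $z\in Z'\cap Q$, are $c\rho$-separated. They split into boundedly many $\rho$-separated families, so \eqref{kakeya} applies with $d=N+1$. Let $\Sigma=\sum_z|\widetilde T_z|$. By H\"older's inequality,
\begin{equation*}
c\,\delta^{2N+2}\Sigma\le\int_{\Phi(E_Q)}\sum_z\one_{\widetilde T_z}\le C_\eps\rho^{-\eps}|\Phi(E_Q)|^{\frac1{N+1}}\Sigma^{\frac N{N+1}}.
\end{equation*}
Since $\Sigma\ge c\rho^N\#(Z'\cap Q)$ and $|\Phi(E_Q)|\le C\delta^{-1}\rho^N|E_Q|$, we obtain \eqref{cells1}.
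\end{proof}

\begin{lem}[\textbf{Heavy packets}]
\label{lemheavy}
Let $u$ be as in Theorem~$\ref{thmgain}$, let $F=\vi u_t+\Delta u$, and let
\begin{equation}
\label{h}
h=\int_0^{\frac12}U(-t)u(t)\,\d t-\int_{\frac12}^1U(-t)u(t)\,\d t.
\end{equation}
Then
\begin{equation*}
\sum_{z\in Z_\delta}|\langle h,g_z\rangle|^2\le C\delta^{-A}n^{\beta\sigma}\Big(\|u\|_{L^p(S)}+n^\sigma\sup_{0\le t\le1}\|u(t)\|_2\Big)\|F\|_{L^{p'}(S)}.
\end{equation*}
\end{lem}

\begin{proof}
Let $b_z(t)=\langle u(t),\psi_z(t)\rangle$. Since $\psi_z\in C^\infty([0,1];\Sr(\R^N))$ is a free solution, $b_z$ is absolutely continuous and $b_z'(t)=-\vi\langle F(t),\psi_z(t)\rangle$. The $C^1$ map $H(b)=|b|b$ on $\C$ satisfies
\begin{equation*}
\Re\big((H(b)-H(\tilde b))\overline{(b-\tilde b)}\big)=\frac{|b|+|\tilde b|}2\Big(|b-\tilde b|^2+(|b|-|\tilde b|)^2\Big)\ge\frac12|b-\tilde b|^3,
\end{equation*}
and its differential at $b$ has norm $2|b|$. Hence, for $t,t'\in[0,1]$,
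\begin{equation*}
|b_z(t)-b_z(t')|^2\le2|H(b_z(t))-H(b_z(t'))|\le4\int_0^1|b_z||b_z'|.
\end{equation*}
As $\langle h,g_z\rangle=\int_0^{1/2}\big(b_z(t)-b_z(t+\frac12)\big)\d t$, we deduce that
\begin{equation}
\label{heavy1}
|\langle h,g_z\rangle|^2\le\int_0^1|b_z(t)||b_z'(t)|\,\d t.
\end{equation}

Fix $t$ and $j$. Let $\mu_j=\#Z(t,j)$ and $\chi_j(x)=(1+|x-j|^2)^{-N}$. For $z\in Z(t,j)$, the function $\widetilde\psi_z=\chi_j^{-2}\psi_z(t)$ is bounded by $C$ in $L^2$ and in $L^\infty$. Because $\chi_j^{-2}$ is a polynomial, the Fourier transform of $\widetilde\psi_z$ is supported in $k+[-1,1]^N$. Distinct elements of $Z(t,j)$ have distinct values of $k$, so these supports have bounded overlap. It follows that the operator
\begin{equation*}
\vphi\longmapsto\big(\langle\vphi,\widetilde\psi_z\rangle\big)_{z\in Z(t,j)}
\end{equation*}
has norm at most $C$ from $L^2$ to $\ell^2$. Its norm from $L^1$ to $\ell^2$ is at most $C\mu_j^{1/2}$. By the Riesz--Thorin theorem, its norm from $L^p$ to $\ell^2$ is at most $C\mu_j^\sigma$. We apply these bounds to $\chi_j^2u(t)$ and to $\chi_j^2F(t)$. Since $\chi_j\le1$ and $\|\chi_j^2F(t)\|_2\le C\|\chi_jF(t)\|_{p'}$, the Cauchy--Schwarz inequality yields
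\begin{equation*}
\sum_{z\in Z(t,j)}|b_z(t)||b_z'(t)|\le C\min\big\{\mu_j^\sigma\|\chi_ju(t)\|_p,\ \|\chi_ju(t)\|_2\big\}\,\|\chi_jF(t)\|_{p'}.
\end{equation*}
Use the first term of the minimum when $\mu_j\le n^\beta$, and the second one otherwise. Since $\sum_j\chi_j\le C$, the sequence $(\|\chi_j\vphi\|_r)_j$ has $\ell^r$-norm at most $C\|\vphi\|_r$ for $1\le r\le\infty$. We sum over $j$ by H\"older's inequality, with $\frac1p+\frac1{p'}=1$ in the first case and $\sigma+\frac12+\frac1{p'}=1$ in the second. By Lemma~\ref{lemcells},
\begin{equation*}
\sum_{z\in Z_\delta}|b_z(t)||b_z'(t)|\le C\Big(n^{\beta\sigma}\|u(t)\|_p+\big(\delta^{-A}n^{1+\beta}\big)^\sigma\|u(t)\|_2\Big)\|F(t)\|_{p'}.
\end{equation*}
We conclude by integrating in $t$ and using \eqref{heavy1}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thmgain}}]
Let $F=\vi u_t+\Delta u$. By homogeneity, we may assume that the three norms on the right-hand side of \eqref{gain} are at most $1$. Let $R\ge1$ and $E=\{(t,x)\in S;\ |u(t,x)|>R\}$. Then $|E_t|\le R^{-2}\le1$ for almost every $t$.

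For a dyadic interval $J\subset[0,1)$, let $\vphi_J$ be the mean value of $U(-t)u(t)$ over $J$. For $l\ge0$, define $u_l(t)=U(t)\vphi_J$ when $t\in J$ and $|J|=2^{-l}$. By the continuity of $u$, $u_l\to u$ in $L^2(S)$ as $l\to\infty$.

\textbf{Step 1: There is $\nu=\nu(N,m)>0$ such that $\|u_{l+1}-u_l\|_{L^2(E)}\le C2^{-\nu l}$.}
Let $\tau=2^{-l}$ and $n=\tau^{-N/2}$. Let $J=[t_J,t_J+\tau)$ be dyadic, and write $S_J=J\times\R^N$. Set
\begin{equation*}
\widetilde u(t,x)=\tau^{\frac N4}u(t_J+\tau t,\sqrt\tau x),\qquad\widetilde E=\big\{(t,x)\in S;\ (t_J+\tau t,\sqrt\tau x)\in E\big\},
\end{equation*}
and $\widetilde F=\vi\widetilde u_t+\Delta\widetilde u$. Then $|\widetilde E|\le n$, $\|\widetilde u(t)\|_2\le1$, and
\begin{equation*}
\|\widetilde u\|_{L^p(S)}=n^\sigma\tau^{-\frac1p}\|u\|_{L^p(S_J)},\qquad\|\widetilde F\|_{L^{p'}(S)}=n^{-\sigma}\tau^{\frac1p}\|F\|_{L^{p'}(S_J)}.
\end{equation*}
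Let $h$ be given by \eqref{h} with $\widetilde u$ in place of $u$, so that $\|h\|_2\le1$. Under this change of variables, $u_{l+1}-u_l$ becomes $U(t)h$ for $t<\frac12$ and $-U(t)h$ for $t>\frac12$. Therefore
\begin{equation*}
\|u_{l+1}-u_l\|_{L^2(E\cap S_J)}^2=\tau\|U(\cdot)h\|_{L^2(\widetilde E)}^2.
\end{equation*}
Write $U(t)h=\sum_z\langle h,g_z\rangle\psi_z(t)$, and let $0<\delta\le1$. We estimate the packets which are light for $\widetilde E$ by Lemma~\ref{lemlight}, and the heavy ones by \eqref{frame} and Lemma~\ref{lemheavy}. This gives
\begin{equation*}
\|U(\cdot)h\|_{L^2(\widetilde E)}^2\le C_\eps n^\eps\delta^{\frac1{N+2}}+C\delta^{-A}n^{\beta\sigma}\Big(\|u\|_{L^p(S_J)}+\tau^{\frac1p}\Big)\|F\|_{L^{p'}(S_J)}.
\end{equation*}
There are $\tau^{-1}$ intervals $J$. By H\"older's inequality, $\sum_J\big(\|u\|_{L^p(S_J)}+\tau^{1/p}\big)\|F\|_{L^{p'}(S_J)}\le2$. Hence
\begin{equation*}
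\|u_{l+1}-u_l\|_{L^2(E)}^2\le C_\eps\tau^{-\frac{N\eps}2}\delta^{\frac1{N+2}}+C\delta^{-A}\tau^{1-\frac{N\sigma\beta}2}.
\end{equation*}
By \eqref{beta}, the number $\nu_0=1-\frac{N\sigma\beta}2$ is positive. Take $\delta=\tau^{\nu_0/(2A)}$, and then $\eps$ small enough. Both terms are now bounded by a constant times a positive power of $\tau$, as claimed.

\textbf{Step 2: Conclusion.}
The Strichartz estimate on each of the $2^l$ intervals gives $\|u_l\|_{L^{q_0}(S)}\le C2^l$. Since $|E|\le R^{-2}$, H\"older's inequality and Step~1 imply that
\begin{equation*}
\|u\|_{L^2(E)}\le\|u_l\|_{L^2(E)}+C2^{-\nu l}\le C2^lR^{-\frac2{N+2}}+C2^{-\nu l},
\end{equation*}
for every $l\ge0$. Choosing $l$ such that $2^l\le R^{1/(N+2)}<2^{l+1}$, we obtain
\begin{equation*}
\int_{\{|u|>R\}}|u|^2\le CR^{-2\nu_1},\qquad\text{where }\nu_1=\frac{\min\{1,\nu\}}{N+2}.
\end{equation*}
With $q=2+\nu_1$, it follows that
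\begin{equation*}
\int_S|u|^q\le\int_S|u|^2+\sum_{l\ge0}2^{(l+1)\nu_1}\int_{\{|u|>2^l\}}|u|^2\le C.\qedhere
\end{equation*}
\end{proof}

\section{Proofs of the finite time extinction theorems}
\label{proofext}

In the following lemma, $|u|^0$ stands for the constant function $1$.

\begin{lem}
\label{lemabs}
Suppose that Assumption~$\ref{assN}$ holds and let $\alpha_0,\alpha_1>0$. Let $u\in C([0,\infty);L^2(\R^N))$. Assume that the distribution $F=\vi u_t+\Delta u$ is a function with $|F|\le\alpha_1|u|^m$ almost everywhere, and that
\begin{equation}
\label{abs}
\|u(t)\|_2^2+\alpha_0\int_{t_0}^t\|u(t')\|_{m+1}^{m+1}\,\d t'\le\|u(t_0)\|_2^2,\qquad\text{for all }t\ge t_0\ge0.
\end{equation}
Then $u(t)=0$ for every $t\ge C_\star\|u(0)\|_2^\gamma$, where $C_\star$ depends only on $\alpha_0$, $\alpha_1$, $N$ and $m$.
\end{lem}

\begin{proof}
All constants in this proof depend only on $\alpha_0$, $\alpha_1$, $N$ and $m$. Let $p=m+1$, and suppose first that $\|u(0)\|_2=1$. By \eqref{abs}, the function $\|u(t)\|_2$ is nonincreasing and $\|u\|_{L^p(S)}\le C$. Hence $\|F\|_{L^{p'}(S)}\le\alpha_1\|u\|_{L^p(S)}^m\le C$, and Theorem~\ref{thmgain} gives $\|u\|_{L^q(S)}\le C$. Define $\theta\in(0,1)$ by $\frac12=\frac\theta p+\frac{1-\theta}q$. By H\"older's inequality and \eqref{abs},
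\begin{equation*}
\|u(1)\|_2\le\|u\|_{L^2(S)}\le C\|u\|_{L^p(S)}^\theta\le C\big(1-\|u(1)\|_2^2\big)^{\frac\theta p}.
\end{equation*}
It follows that $\|u(1)\|_2\le\kappa$, for a constant $\kappa\in(0,1)$.

The hypotheses are invariant under forward translations in time and under $u\mapsto u_\lambda$, with the same $\alpha_0$ and $\alpha_1$. If $u(t)\ne0$, we apply the above to $(u(t+\cdot))_\lambda$ with $\lambda=\|u(t)\|_2^\gamma$. We find that
\begin{equation*}
\big\|u\big(t+\|u(t)\|_2^\gamma\big)\big\|_2\le\kappa\|u(t)\|_2,\qquad\text{for all }t\ge0.
\end{equation*}
Let $t_0=0$ and $t_{l+1}=t_l+\|u(t_l)\|_2^\gamma$. Then $\|u(t_l)\|_2\le\kappa^l\|u(0)\|_2$ and $t_l\le(1-\kappa^\gamma)^{-1}\|u(0)\|_2^\gamma$ for every $l$. Since the norm is nonincreasing, the lemma holds with $C_\star=(1-\kappa^\gamma)^{-1}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thmext}}]
By Theorem~\ref{thmweak}, Lemma~\ref{lemabs} applies to $u(T_0+\cdot)$ with $\alpha_0=2\,\Im(a)$ and $\alpha_1=|a|$. This proves $a)$.

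For $b)$, let $\eps_\star=(4C_\star)^{-1/\gamma}$. The case $T_0=0$ is trivial, so let $T_0>0$ and $t_l=(1-2^{-l})T_0$. We show by induction that
\begin{equation}
\label{indb}
\|u(t_l)\|_2\le\eps_\star\big(2^{1-l}T_0\big)^{\frac1\gamma}.
\end{equation}
This is true for $l=0$, by \eqref{small}. Assume it for some $l$, and let $v$ be the weak solution with no source and $v(0)=u(t_l)$. We have
\begin{equation*}
C_\star\|u(t_l)\|_2^\gamma\le2^{-l-1}T_0=t_{l+1}-t_l,
\end{equation*}
so $v(t_{l+1}-t_l)=0$ by $a)$. Applying \eqref{contr} to $u(t_l+\cdot)$ and $v$, and then \eqref{small}, we get
\begin{equation*}
\|u(t_{l+1})\|_2\le\int_{t_l}^{t_{l+1}}\|f(t)\|_2\,\d t\le\eps_\star\big(2^{-l}T_0\big)^{\frac1\gamma}.
\end{equation*}
This proves \eqref{indb}. Letting $l\to\infty$ gives $u(T_0)=0$, and we conclude by $a)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thmopt}}]
1) Let $K=\sup\{T(u_0);\ \|u_0\|_2=1\}$. It is finite by Theorem~\ref{thmext}, and positive because solutions are continuous in $L^2(\R^N)$. The map $u\mapsto u_\lambda$ multiplies the extinction time by $\lambda^{-1}$ and the initial norm by $\lambda^{-1/\gamma}$. The result follows.

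2) Let $\vphi\in L^2(\R^N)$ satisfy $|\vphi|>|a|$ on a set of positive measure. By 1) of Theorem~\ref{thmweak}, the weak solution with zero initial value and source $f(t)=\vphi$ is not identically zero. Let $t_1>0$ be a time at which it is nonzero. For $0<t_2<t_1$, let $v$ be the weak solution with $v(0)=0$ and source $f^0(t)=\one_{(0,t_2)}(t)\vphi$, $t\in\R$. By \eqref{contr}, we may fix $t_2$ so close to $t_1$ that $v(t_1)\ne0$.

For $\lambda>t_1/T_0$, let $t_\lambda=T_0-t_1/\lambda$ and $f(t)=f^0_\lambda(t-t_\lambda)$, with the notation of \eqref{scaling}. Let $u$ be the weak solution with $u_0=0$ and source $f$. By \eqref{contr}, $u(t_\lambda)=0$. By uniqueness, $u(t_\lambda+\cdot)=v_\lambda$, so that $u(T_0)=v_\lambda(t_1/\lambda)\ne0$. Moreover, $f(t)=0$ for $t\ge T_0-\frac{t_1-t_2}\lambda$, and
\begin{equation*}
\int_0^\infty\|f(t)\|_2\,\d t=\lambda^{-\frac1\gamma}t_2\|\vphi\|_2.
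\end{equation*}
Since $\alpha<\frac1\gamma$, this is at most $\eps\big(\frac{t_1-t_2}\lambda\big)^\alpha$ for $\lambda$ large enough. Then $f$ has the required property.
\end{proof}

\end{document}
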